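\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algcompatible,float}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\ipc}[2]{\langle #1,#2\rangle}
\newcommand{\bigO}[1]{\mathcal{O}(#1)}
\newcommand{\bigOt}[1]{\widetilde{\mathcal{O}}(#1)}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Optimal quantum-inspired stochastic regression\\ via an unbiased estimator of the pseudoinverse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the classical complexity of low-rank regression under length-square sampling access. Let $x=A^+b$, let $\kappa_F=\nrm{A}_F\nrm{A^+}$, and let $\rho\geq1$ bound the scaled residual $\nrm{A^+}\nrm{b-Ax}/\nrm{x}$. We show that query access to an $\eps$-approximation of $x$ costs $\Theta(\kappa_F^4\rho^2/\eps^2)$, and that one sample from $x$ with total variation error $\eps$ costs $\widetilde{\Theta}(\kappa_F^4\rho^2/\eps)$. The upper bounds come from an exactly unbiased estimator of $A^+b$, which simulates a harmonic oscillator for a random time using one row and one column of $A$ per step. The method needs no assumption on the rank: it applies any function with $f(0)=0$, $|f|\leq1$ and $|f''|\leq L^2$ to the singular values in time $\bigOt{L^4\nrm{A}_F^4/\eps^2}$, which is again optimal up to logarithmic factors.
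\end{abstract}

\section{Introduction}

Quantum computers can invert a matrix, in an operational sense, in time logarithmic in its dimension~\cite{HHL09}. Following Tang's work on recommendation systems~\cite{Tan19}, Gily\'en, Lloyd and Tang~\cite{GLT18} and Chia, Lin and Wang~\cite{CLW18} showed that for low-rank matrices a classical computer with length-square sampling access can do so too. The remaining quantum advantage lies in the dependence on the conditioning, the Frobenius norm and the precision. A series of papers has lowered the classical exponents~\cite{CGL22,GST22,CCH22,SM22,BT24,CKR25}, and the exponent of the Frobenius norm was recently settled at constant condition number and precision~\cite{CHKO26}. In this work we give a faster algorithm, together with a lower bound that matches it in all of these parameters simultaneously.

The input is a non-zero matrix $A\in\C^{m\times n}$ and a vector $b\in\C^m$. Writing the singular value decomposition with $\sigma_\ell>0$, the vector we are after is the least-squares solution of smallest norm:
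\[
A=\sum_{\ell}\sigma_\ell\,u^{(\ell)}{v^{(\ell)}}^\dagger,\qquad
x:=A^+b=\sum_{\ell}\frac{\ipc{u^{(\ell)}}{b}}{\sigma_\ell}\,v^{(\ell)}.
\]
Assume that $A$ has rank at most $k$, that $\nrm{A}\leq1$ and $\nrm{A^+}\leq\kappa$, and that $\nrm{Ax}=\Omega(\nrm{b})$. The main theorem of~\cite{GLT18} then provides query and sample access to an $\eps$-approximation of $x$ in time $\bigOt{\kappa^{16}k^6\nrm{A}_F^6/\eps^6}$. Under the same assumptions we obtain
\[
\bigOt{\kappa^4k\nrm{A}_F^2/\eps^2},
\]
and none of the four exponents can be lowered while keeping the others. That paper also suggested inverting a matrix of high rank on its well-conditioned part, and applying other smooth functions to the singular values. Both were carried out in~\cite{CGL22,BT24}, and our method gives the optimal exponents for these tasks as well.

\section{The algorithm}

We write $\nrm{\cdot}$ for the Euclidean and operator norms, $\nrm{\cdot}_F$ for the Frobenius norm, and $\nrm{w}_1=\sum_s|w_s|$. Rows and columns are denoted by $A_{i.}$ and $A_{.j}$, and standard basis vectors by $e_i$. The \emph{length-square distribution} of $v\neq0$ is $q^{(v)}_j=|v_j|^2/\nrm{v}^2$.

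Our input model is that of~\cite{GLT18}. \emph{Length-square access} to $A$ lets us query entries, row norms and $\nrm{A}_F$, draw a row index $i$ with probability $\nrm{A_{i.}}^2/\nrm{A}_F^2$, and draw from the length-square distribution of a given row. Of $b$ we can only query entries. Each of these operations has unit cost, as do exact arithmetic, elementary functions and uniform random numbers.\footnote{The usual tree data structure multiplies all running times by $\bigO{\log(mn)}$. The notation $\bigOt{T}$ hides factors poly-logarithmic in $T$ and in $1/\eta$, where $\eta$ is the failure probability.} For the regression problem we are given $\kappa,\rho\geq1$ such that
\begin{equation}\label{eq:promise}
\nrm{A}\leq1,\qquad \nrm{A^+}\leq\kappa,\qquad x\neq0,\qquad \kappa\nrm{b-Ax}\leq\rho\nrm{x},
\end{equation}
and we set $\kappa_F:=\kappa\nrm{A}_F$. The rank of $A$ is then at most $\kappa_F^2$. Consistent systems have $\rho=1$, and the assumption $\nrm{Ax}=\Omega(\nrm{b})$ gives $\rho=\bigO{\kappa}$.

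The idea is to follow the harmonic oscillator $\dot y=A^\dagger p$, $\dot p=b-Ay$ from $y=p=0$. Its position at time $\tau$ is $x-\cos(\tau\sqrt{A^\dagger A})x$, and for a suitable random $\tau$ the cosine averages to exactly zero. Scale so that $\nrm{A}_F=1$. In a step of length $h$ we replace $A^\dagger$ by one sampled row and $A$ by one sampled column. Since the exact motion conserves energy, the effect on the mean squared error is only of order $h^2$. Hence we reach time $\tau\approx\kappa_F$ in about $\kappa_F^2$ steps, each of which costs about $\kappa_F^2$. Taking a Poisson number of steps removes the discretisation error. This is Algorithm~\ref{alg:main}.

\begin{theorem}[Correctness]\label{thm:main}
There is a function $\varphi\colon\R\to[0,1]$, vanishing outside $(-1,1)$, such that for every $A$, $b$ and $\kappa$ with $\kappa_F=\kappa\nrm{A}_F\geq1$ the output of Algorithm~\ref{alg:main} satisfies
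\[
\E[X]=\sum_\ell\frac{1-\varphi(\kappa\sigma_\ell)}{\sigma_\ell}\ipc{u^{(\ell)}}{b}\,v^{(\ell)},\qquad
\E\nrm{X}^2=\bigO{\Delta},\qquad \E\nrm{w}_1^2=\bigO{\kappa_F^2\Delta},
\]
where $\Delta:=\min_y\big(\nrm{y}^2+\kappa^2\nrm{b-Ay}^2\big)$. In particular, \eqref{eq:promise} implies $\E[X]=x$ and $\Delta\leq2\rho^2\nrm{x}^2$.
\end{theorem}

Thus, whatever the rank, the singular values above $1/\kappa$ are inverted exactly in expectation. Averaging independent runs leads to the following bounds.

\begin{theorem}[Complexity]\label{thm:cplx}
Assume~\eqref{eq:promise}, let $\eps,\eta\in(0,1/2]$, and let $k\leq\kappa_F^2$ be a known upper bound on the rank of $A$.
\begin{enumerate}
\item[(a)] In time $\bigO{\kappa_F^4\rho^2/\eps^2}$ we can compute a sparse $y$ such that, with probability at least $9/10$, the vector $\tilde x=A^\dagger y$ satisfies $\nrm{\tilde x-x}\leq\eps\nrm{x}$. A query to $\tilde x$ costs $\bigO{\kappa_F^2\rho^2/\eps^2}$.
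\item[(b)] In time $\bigOt{\kappa_F^4+k\kappa_F^2\rho^2/\eps^2}$ we can compute, with probability at least $1-\eta$, such a $y$ for which a query to $\tilde x$ costs $\bigOt{k}$ and a sample from $q^{(\tilde x)}$ has expected cost $\bigOt{k\kappa_F^2}$.
\item[(c)] In time $\bigOt{\kappa_F^4+k\kappa_F^2\rho^2/\eps}$ we can output an index whose distribution is $\eps$-close to $q^{(x)}$ in total variation distance.
\end{enumerate}
\end{theorem}

The running times in (a)--(c) hold on every execution, and this is also how we count in the lower bound. The lower bound makes no assumption on how $\tilde x$ is represented.

\begin{theorem}[Optimality]\label{thm:lower}
Let $\kappa\geq4$, $F\geq2$, $\rho\geq1$ and $0<\eps\leq10^{-6}$. Consider classical algorithms that have length-square access to $A$, $A^\dagger$ and $b$, and work for all inputs satisfying~\eqref{eq:promise} and $\nrm{A}_F\leq F$.
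\begin{enumerate}
\item[(a)] If the algorithm answers queries to a vector $\tilde x$ such that $\nrm{\tilde x-x}\leq\eps\nrm{x}$ with probability at least $2/3$, then its preprocessing and a single query together need $\Omega(\kappa^4F^4\rho^2/\eps^2)$ accesses.
\item[(b)] If it outputs an index whose distribution is $\eps$-close to $q^{(x)}$ in total variation distance, then it needs $\Omega\big(\kappa^4F^4\rho^2/(\eps\log(\kappa F/\eps))\big)$ accesses.
\end{enumerate}
For $\rho=1$ this holds even for consistent systems, and for $\rho\leq\kappa$ even if $\nrm{Ax}\geq\nrm{b}/\sqrt2$.
\end{theorem}

Driving the oscillator with a time-dependent force gives other functions of the singular values. Write $f(A^\dagger):=\sum_\ell f(\sigma_\ell)v^{(\ell)}{u^{(\ell)}}^\dagger$.

\begin{theorem}[Smooth functions]\label{thm:svt}
Let $\nrm{A}\leq1\leq\nrm{A}_F$, $L\geq1$ and $\eps\in(0,1/2]$. Let $f\in C^2[0,1]$ satisfy $f(0)=0$, $|f|\leq1$ and $|f''|\leq L^2$, and suppose that $f$ and $f'$ can be evaluated at unit cost. In time $\bigOt{L^4\nrm{A}_F^4/\eps^2}$ we can compute a sparse $y$ such that $\nrm{A^\dagger y-f(A^\dagger)b}\leq\eps\nrm{b}$ with probability at least $9/10$.
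\end{theorem}

Let us compare with earlier work. When $\nrm{Ax}=\Omega(\nrm{b})$, Theorem~\ref{thm:cplx}(a) gives $\bigO{\kappa_F^4\kappa^2/\eps^2}$. The best previous bounds were $\bigOt{\kappa_F^6\kappa^2/\eps^4}$ by Gily\'en, Song and Tang~\cite{GST22}, $\bigOt{\kappa_F^4\,\mathrm{poly}(\kappa)/\eps^4}$ by Chepurko et al.~\cite{CCH22}, and, for additive error after preprocessing, $\bigOt{\kappa_F^4\kappa^7/\eps^2}$ by Bakshi and Tang~\cite{BT24}. For consistent systems we get $\bigO{\kappa_F^4/\eps^2}$. Here Chen et al.~\cite{CKR25}, building on Shao and Montanaro~\cite{SM22}, need $\bigOt{\kappa_F^4\kappa^2/\eps^2}$ for the description and $\bigOt{\kappa_F^4\kappa^6}$ per sample. For an odd polynomial $p$ of degree $d$ bounded on $[-1,1]$, the algorithm of~\cite{BT24} takes time $\bigOt{d^{11}\nrm{A}_F^4/\eps^2}$. By the inequalities of Markov and Bernstein, Theorem~\ref{thm:svt} replaces $d^{11}$ by $d^8$ for $p(A^\dagger)$, and by $d^4$ for $p(A^\dagger/2)$.

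As for lower bounds, Mande and Shao~\cite{MS25} proved $\widetilde\Omega(\kappa_F^2)$. Chakrabarti, Herman, Kim and Ozgul~\cite{CHKO26} proved $\Omega(F^4/\log F)$ for sampling at constant $\kappa$ and $\eps$, and Theorem~\ref{thm:lower}(b) extends their bound to all parameters. On the quantum side, for a consistent system the state $x/\nrm{x}$ can be prepared at cost $\bigOt{\kappa_F\,\mathrm{polylog}(1/\eps)}$~\cite{CGJ19,GSLW19}.

\begin{algorithm}[H]
\caption{Unbiased stochastic regression via a sampled oscillator}\label{alg:main}
\begin{algorithmic}[1]
\STATEx {\bf Input:} Length-square access to $A$, query access to $b$, and the number $\kappa_F\geq1$.
\STATE {\bf Init:} Draw $\xi\in\R$ with density proportional to $(\sin(\xi/6)/\xi)^6$. Set $\tau=\kappa_F|\xi|$ and $h=1/(1+\tau)$. Draw $N\sim\mathrm{Poisson}(\tau/h)$. Set $\beta_0=0$ and $\beta_1=\dots=\beta_N=h$.
\STATE {\bf Sample rows:} Draw $r=2N+\lceil h^{-2}\rceil$ independent length-square row indices $i_1,\dots,i_r$. Implicitly define $R_{s.}=A_{i_s.}/\nrm{A_{i_s.}}$ and $b'_s=b_{i_s}/\nrm{A_{i_s.}}$.
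\STATE {\bf Sample columns:} Draw $j_1,\dots,j_N$ independently from $q_j:=\nrm{R_{.j}}^2/r$, each time by length-square sampling a uniformly random row of $R$.
\STATE {\bf Evolve:} For $t=1,\dots,N$ compute
\[
w_t=h\Big(b'_t\sum_{s=0}^{t-1}\beta_s-\sum_{s=1}^{t-1}R_{tj_s}z_s\Big),\qquad
z_t=\frac{h}{q_{j_t}}\sum_{s=1}^{t-1}\overline{R_{sj_t}}\,w_s .
\]
\STATE {\bf Output:} The indices $i_1,\dots,i_N$ and $w\in\C^N$, describing $X:=\sum_{t=1}^Nw_tR_{t.}^\dagger$.
\end{algorithmic}
\end{algorithm}

Several ingredients are borrowed. Sampling columns from sampled rows is due to Frieze, Kannan and Vempala~\cite{FKV04}, and iterations with one row and one column per step appear in sublinear algorithms for matrix games~\cite{GK95,CHW12}. Simulating unitary dynamics by small random steps is the idea of qDRIFT~\cite{Cam19}, and Poisson clocks remove discretisation error in~\cite{GD24}. Random evolution times with compactly supported characteristic function come from~\cite{BKS09}. Frictionless Hamiltonian flows are used for optimisation in~\cite{Wan24,FW25}.

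\section{Correctness of Algorithm~\ref{alg:main}}\label{sec:correct}

Dividing $A$ and $b$ by $\nrm{A}_F$ and multiplying $\kappa$ by $\nrm{A}_F$ changes neither the algorithm nor the statement of Theorem~\ref{thm:main}. So in this section we assume $\nrm{A}_F=1$ and $\kappa=\kappa_F$. We first analyse Steps 2--5 for arbitrary fixed $h\in(0,1]$, $N\geq0$ and $\beta_0,\dots,\beta_N\in\C$, and then average over Step~1.

For $0\leq t\leq N$ let
\[
x_t:=\sum_{s=1}^tw_sR_{s.}^\dagger,\qquad p_t:=\sum_{s=0}^t\beta_sb-\sum_{s=1}^tz_sA_{.j_s},
\]
so that $X=x_N$. With $P_t:=e_{i_t}e_{i_t}^\dagger/\nrm{A_{i_t.}}^2$ and $Q_t:=e_{j_t}e_{j_t}^\dagger/q_{j_t}$, Step~4 reads
\begin{equation}\label{eq:rec}
x_{t}=x_{t-1}+hA^\dagger P_{t}\,p_{t-1},\qquad p_{t}=p_{t-1}-hAQ_{t}\,x_{t-1}+\beta_{t}b.
\end{equation}
We compare this with the deterministic sequence $\psi_t=(\bar x_t,\bar p_t)$ given by
\begin{equation}\label{eq:mean}
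\psi_0=\beta_0(0,b),\quad \psi_t=M\psi_{t-1}+\beta_t(0,b),\qquad M:=I+hJ,\quad J:=\begin{pmatrix}0&A^\dagger\\-A&0\end{pmatrix}.
\end{equation}
Since $J^\dagger=-J$ and $\nrm{J}\leq1$, we have $\nrm{M}^2\leq1+h^2$.

\subsection{The error caused by sampling}

We do not know the column norms of $A$, and $q_j$ may be much smaller than $\nrm{A_{.j}}^2$. Therefore the Euclidean norm of $p_t$ may have a huge second moment. However, the algorithm only reads $p_t$ on the sampled rows that it has not used yet, so we measure it there:
\[
\nrm{p}_{(t)}^2:=p^\dagger D_tp,\qquad D_t:=\frac1{r-t}\sum_{s=t+1}^rP_s .
\]

\begin{lemma}[Approximate conservation of energy]\label{lem:energy}
For $0\leq t\leq N$ we have $\E[x_t]=\bar x_t$ and
\[
\mathcal E_t:=\E\Big[\nrm{x_t-\bar x_t}^2+\nrm{p_t-\bar p_t}_{(t)}^2\Big]\leq3h^2\sum_{s=0}^{t-1}(1+4h^2)^{t-1-s}\nrm{\psi_s}^2 .
\]
\end{lemma}

\begin{proof}
First condition on all the rows. The vector $x_{t-1}$ is a combination of sampled rows, so it vanishes wherever $q$ does, and $Q_tx_{t-1}$ averages over $j_t$ to $x_{t-1}$. Hence the conditional means of $x_t$ and $p_t$ obey~\eqref{eq:rec} with $Q_t$ replaced by $I$. That recursion does not involve $q$, so its state at time $t-1$ is independent of $i_t$. As $\E[A^\dagger P_t]=A^\dagger$, averaging over the rows gives~\eqref{eq:mean}.

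For the second claim we record three facts. Since $R$ has unit rows and $r-t\geq r/2$,
\begin{equation}\label{eq:f1}
\nrm{Ay}_{(t)}\leq\nrm{y}\quad\text{for all }y,\qquad \nrm{A_{.j}}_{(t)}^2=\frac1{r-t}\sum_{s>t}|R_{sj}|^2\leq2q_j .
\end{equation}
Next, for every $p$ and $s$,
\begin{equation}\label{eq:f2}
\nrm{A^\dagger P_sp}^2=p^\dagger P_sp,\qquad\text{and so}\qquad \E\nrm{A^\dagger(P_s-I)\bar p_t}^2\leq\nrm{\bar p_t}^2 .
\end{equation}
Finally, $g_t:=A^\dagger(D_t-I)\bar p_t$ is an average of $r-t\geq h^{-2}$ independent centred vectors, whence
\begin{equation}\label{eq:f3}
\E\nrm{g_t}^2\leq h^2\nrm{\bar p_t}^2 .
\end{equation}

Fix $t<N$. Let $\E_t$ denote expectation conditioned on $i_1,\dots,i_t$, on $j_1,\dots,j_t$, and on the \emph{unordered} multiset $\{i_{t+1},\dots,i_r\}$. These data determine $x_t$, $p_t$, $D_t$ and $q$. Because $q$ is symmetric in the rows, the remaining rows are conditionally in uniformly random order, independently of $j_{t+1}\sim q$. Consequently
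\[
\E_t[P_{t+1}]=\E_t[D_{t+1}]=D_t,\qquad \E_t[Q_{t+1}x_t]=x_t .
\]
The errors $\hat x_t:=x_t-\bar x_t$ and $\hat p_t:=p_t-\bar p_t$ satisfy
\begin{align*}
\hat x_{t+1}&=\hat x_t+hA^\dagger P_{t+1}\hat p_t+hA^\dagger(P_{t+1}-I)\bar p_t,\\
\hat p_{t+1}&=\hat p_t-hA\hat x_t-hA(Q_{t+1}-I)x_t .
\end{align*}
Squaring the first equation and using~\eqref{eq:f2} gives
\begin{equation}\label{eq:xstep}
\E\nrm{\hat x_{t+1}}^2\leq\E\Big[\nrm{\hat x_t}^2+2h\re\ipc{\hat x_t}{A^\dagger D_t\hat p_t+g_t}+2h^2\nrm{\hat p_t}_{(t)}^2\Big]+2h^2\nrm{\bar p_t}^2 .
\end{equation}
In the second equation the last term has conditional mean zero, and by~\eqref{eq:f1}
\[
\E_t\nrm{A(Q_{t+1}-I)x_t}_{(t)}^2\leq\sum_{j:\,q_j>0}\frac{|(x_t)_j|^2}{q_j}\nrm{A_{.j}}_{(t)}^2\leq2\nrm{x_t}^2 .
\]
Moreover $\hat p_{t+1}$ is conditionally independent of $D_{t+1}$. Therefore
\begin{equation}\label{eq:pstep}
\E\nrm{\hat p_{t+1}}_{(t+1)}^2=\E\nrm{\hat p_{t+1}}_{(t)}^2\leq\E\Big[\nrm{\hat p_t}_{(t)}^2-2h\re\ipc{A\hat x_t}{D_t\hat p_t}+h^2\nrm{\hat x_t}^2+2h^2\nrm{x_t}^2\Big].
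\end{equation}
When we add~\eqref{eq:xstep} and~\eqref{eq:pstep}, the inner products with $D_t\hat p_t$ cancel. We bound $2h|\ipc{\hat x_t}{g_t}|$ by $h^2\nrm{\hat x_t}^2+\nrm{g_t}^2$, and use~\eqref{eq:f3} and $\E\nrm{x_t}^2=\E\nrm{\hat x_t}^2+\nrm{\bar x_t}^2$. The result is
\[
\mathcal E_{t+1}\leq(1+4h^2)\mathcal E_t+3h^2\nrm{\psi_t}^2 .
\]
Since $\mathcal E_0=0$, the lemma follows.
\end{proof}

\subsection{Averaging over the evolution time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi(s):=\E\cos(s\xi)$. Up to a constant, $\sin(\xi/6)/\xi$ is the Fourier transform of the indicator of $[-1/6,1/6]$. So $\varphi$ is a positive multiple of the six-fold convolution of this indicator. It takes values in $[0,1]$ and vanishes outside $(-1,1)$. Also $\E[\xi^4]<\infty$, so $\E(1+\tau)^a=\bigO{\kappa_F^a}$ for $0\leq a\leq4$.

For any $y\in\C^n$ we have $(0,b)=-J(y,0)+(0,b-Ay)$. With the $\beta_t$ of Step~1, this turns~\eqref{eq:mean} into
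\begin{equation}\label{eq:solved}
\psi_t=(I-M^t)(y,0)+h\sum_{s=0}^{t-1}M^s(0,b-Ay).
\end{equation}
Take the $y$ that attains $\Delta$, and put $B:=2\nrm{y}+hN\nrm{b-Ay}$ and $\Gamma:=1+9h^2\geq(1+h^2)(1+4h^2)$. Then $\nrm{\psi_t}^2\leq(1+h^2)^NB^2$, and Lemma~\ref{lem:energy} gives $\mathcal E_t\leq\Gamma^NB^2$. For fixed $\tau$ and $N$ we also have $|w_{t+1}|^2=h^2p_t^\dagger P_{t+1}p_t$, so
\[
\E|w_{t+1}|^2=h^2\,\E\nrm{p_t}_{(t)}^2\leq2h^2(\mathcal E_t+\nrm{\psi_t}^2).
\]
By Cauchy--Schwarz it follows that
\[
\E\big[\nrm{X}^2\mid\tau,N\big]\leq2\Gamma^NB^2,\qquad \E\big[\nrm{w}_1^2\mid\tau,N\big]\leq4(hN)^2\Gamma^NB^2 .
\]
For fixed $\tau$ let $N'\sim\mathrm{Poisson}(\Gamma\tau/h)$. Since $h\tau\leq1$, for $a\in\{0,2,4\}$ we have
\[
\E\big[\Gamma^N(hN)^a\big]=e^{9h\tau}\,\E\big[(hN')^a\big]=\bigO{(1+\tau)^a}.
\]
Averaging over $\tau$ now gives both moment bounds.

For the mean take $y=x$ in~\eqref{eq:solved}. Since $A^\dagger(b-Ax)=0$, the vector $(0,b-Ax)$ is fixed by $M$, and the sum does not contribute to $\bar x_N$. The Poisson generating function gives $\E[M^N\mid\tau]=e^{\tau J}$, whose upper left block is $\cos(\tau\sqrt{A^\dagger A})$. Hence $\E[X\mid\tau]=x-\cos(\tau\sqrt{A^\dagger A})x$, and $\E\cos(\tau\sigma_\ell)=\varphi(\kappa\sigma_\ell)$.
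\end{proof}

The moment bounds use only $\E[\xi^4]<\infty$. If we draw $\xi$ from the standard exponential distribution instead, then $\varphi(s)=1/(1+s^2)$, and $X$ is an unbiased estimator of the ridge regression solution $(A^\dagger A+\kappa^{-2}I)^{-1}A^\dagger b$ with the same bounds.

\section{Complexity of Algorithm~\ref{alg:main}}

We can draw $\xi$ in constant expected time by rejection from the Cauchy distribution, and $N$ in time $\bigO{N+1}$. Each of $q_{j_t}$, $w_t$ and $z_t$ is a sum of at most $r$ terms. So the expected cost of a run is
\[
\bigO{\E[r^2]}=\bigO{\E(1+\tau)^4}=\bigO{\kappa_F^4},
\]
and the expected length of its output is $\bigO{\kappa_F^2}$. Average $\bigO{\rho^2/\eps^2}$ independent runs, and abort if the total time or total length exceeds $30$ times the bound on its expectation. By Theorem~\ref{thm:main} and Markov's inequality this proves Theorem~\ref{thm:cplx}(a).

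A run is cheaper if one dimension of the matrix is small. If $n$ is small, we store $\sum_sw_sR_{s.}^\dagger$, $\sum_sz_se_{j_s}$ and $q$ explicitly. If $m$ is small, we store $\sum_sz_sA_{.j_s}$ explicitly, together with the multiplicity and the total coefficient of each row. In this way a run costs $\bigO{r\min(m,n)}$. For parts (b) and (c) we reduce the problem to one with $\bigOt{k}$ columns, followed by one with $\bigOt{k}$ rows.

\subsection{Length-square sampling techniques}

A \emph{sampling matrix} is a matrix whose rows are multiples of standard basis vectors. We use two standard results. The first is a direct consequence of the matrix Chernoff bound.

\begin{lemma}[Subspace embedding by sampling {\cite[Theorem 1.1]{Tro12}}]\label{lem:chernoff}
Let $\Pi$ be an orthogonal projector of rank at most $k$, and let $\pi$ be a distribution with $\Pi_{ii}\leq\Lambda\pi_i$ for all $i$. Let $T$ have $a$ independent rows $e_i^\dagger/\sqrt{a\pi_i}$ with $i\sim\pi$, where $a$ is a large enough constant times $\Lambda\log(2k/\eta)$. With probability at least $1-\eta$, every $u$ in the range of $\Pi$ satisfies $\frac12\nrm{u}^2\leq\nrm{Tu}^2\leq2\nrm{u}^2$.
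\end{lemma}

\begin{lemma}[Randomised Kaczmarz {\cite{SV09,ZF13}}]\label{lem:kacz}
Let $C\neq0$ be a matrix and $g$ a vector. Starting from $y_0=0$, repeatedly draw a length-square row $i$ of $C$ and project onto $\{y:C_{i.}y=C_{i.}g\}$. Then $\E\nrm{y_t-C^+Cg}^2\leq(1-\nrm{C}_F^{-2}\nrm{C^+}^{-2})^t\nrm{g}^2$.
\end{lemma}

The next lemma views length-square sampling as oversampled leverage score sampling, as in~\cite{CCH22}, and estimates leverage scores by random projection, as in~\cite{SS11}.

\begin{lemma}[Few rows and columns]\label{lem:skeleton}
In time $\bigOt{\kappa_F^4}$ we can find sampling matrices $T$ and $S$ with $\bigOt{k}$ rows such that, with probability at least $1-\eta$, $T$ preserves all norms in the range of $A$, and $S$ preserves all norms in the range of $A^\dagger$, up to a factor of $2$.
\end{lemma}

\begin{proof}
We have $(AA^+)_{ii}=\nrm{A_{i.}A^+}^2\leq\kappa^2\nrm{A_{i.}}^2$. So Lemma~\ref{lem:chernoff} applies to length-square row sampling with $\Lambda=\kappa_F^2$, and gives a matrix $T_0$ with $\bigOt{\kappa_F^2}$ rows. The matrix $T_0A$ has the same row space and Frobenius norm as $A$, and $\nrm{(T_0A)^+}\leq\sqrt2\kappa$. Length-square sampling its columns gives, in the same way, a matrix $S_0$ with $c=\bigOt{\kappa_F^2}$ rows for the range of $A^\dagger$. We write down $C:=T_0AS_0^\dagger$ in time $\bigOt{\kappa_F^4}$. It satisfies $\nrm{C}_F\nrm{C^+}\leq2\kappa_F$.

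The projector $\Pi:=C^+C$ has range $S_0\,\mathrm{range}(A^\dagger)$. Draw $\bigOt{1}$ standard complex Gaussian vectors $g$. With high probability, for every $i$ the average of $|(\Pi g)_i|^2$ is within a factor $2$ of $\Pi_{ii}$. For each $g$, Lemma~\ref{lem:kacz} gives a $y$ with $\nrm{y-\Pi g}^2\leq1/c$, with high probability, in $\bigOt{\kappa_F^2}$ steps of cost $\bigO{c}$. Let $\lambda_i$ be $4/c$ plus four times the average of $|y_i|^2$. Then $\Pi_{ii}\leq\lambda_i$ and $\sum_i\lambda_i=\bigO{k}$. Lemma~\ref{lem:chernoff} with $\pi$ proportional to $\lambda$ gives $S_1$ with $\bigOt{k}$ rows, and we set $S:=S_1S_0$. The same procedure applied to $C^\dagger$ gives $T$.
\end{proof}

\subsection{Computing a short description}

\begin{lemma}[Unbiased short description]\label{lem:short}
Suppose that $T$ and $S$ satisfy the conclusion of Lemma~\ref{lem:skeleton}, and let $\delta\in(0,1]$. We can compute a vector $w$ of $\bigOt{k}$ coefficients, describing a combination $\tilde x$ of normalised rows of $A$, such that
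\[
\E[\tilde x]=x,\qquad \E\nrm{\tilde x-x}^2\leq\delta\nrm{x}^2,\qquad \E\nrm{w}_1^2=\bigO{\kappa_F^2\nrm{x}^2}.
\]
The running time is $\bigOt{k\kappa_F^2\rho^2/\delta}$ with probability at least $1-\delta$.
\end{lemma}

\begin{proof}
Let $A=U\Sigma V^\dagger$ be the thin singular value decomposition. The singular values of $TU$ and $SV$ lie in $[1/2,2]$. Hence $A_1:=AS^\dagger$ and $A_2:=TA$ have Frobenius norm within a factor $2$ of $\nrm{A}_F$, and their pseudoinverses have norm at most $2\kappa$. We run Algorithm~\ref{alg:main} on them with parameter $4\kappa_F$. Theorem~\ref{thm:main} then applies with $\kappa$ replaced by a number in $[2\kappa,8\kappa]$.

The matrix $A_1=U\Sigma(SV)^\dagger$ has the same range as $A$. So $y:=A_1^+b$ satisfies $A_1y=Ax$, and $\nrm{y}\leq2\nrm{x}$. The norm of each row of $A_1$ is within a factor $2$ of that of the corresponding row of $A$. We can therefore length-square sample rows of $A_1$ by rejection, with acceptance probability at least $1/16$ and cost $\bigOt{k}$ per trial. Let $\tilde y$ be the average of $\Theta(\rho^2/\delta)$ runs on $(A_1,b)$, and define $x':=A^+A_1\tilde y$. Since $A^+A_1y=x$ and $\nrm{A^+A_1}\leq2$, we get $\E[x']=x$ and $\E\nrm{x'-x}^2\leq\delta\nrm{x}^2/2$.

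Next compute $b_2:=TA_1\tilde y=A_2x'$ in time $\bigOt{k^2}$. The matrix $A_2$ has the same row space as $A$, so the system $(A_2,b_2)$ is consistent and $A_2^+b_2=x'$. Let $\tilde x$ be the average of $\Theta(1/\delta)$ runs on this system, with equal rows merged. Conditioned on $x'$, it has mean $x'$ and mean squared error at most $\delta\nrm{x'}^2/4$. By convexity, its coefficients have conditional second moment $\E\nrm{w}_1^2=\bigO{\kappa_F^2\nrm{x'}^2}$. Since $\E\nrm{x'}^2\leq2\nrm{x}^2$, the three claims follow.

The cost of each run is $\bigOt{k}$ times a random variable with second moment $\bigO{\kappa_F^4}$. These $\Theta(\rho^2/\delta)$ variables are independent, so Chebyshev's inequality gives the time bound.
\end{proof}

\subsection{Sampling from the solution}

The following is Tang's rejection sampler~\cite{Tan19}, with weights adapted to $\nrm{w}_1$.

\begin{lemma}[Sampling a linear combination]\label{lem:reject}
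Let $y=\sum_{s=1}^aw_sR_{s.}^\dagger\neq0$, where $w$ is given and the rows $R_{s.}$ are length-square accessible unit vectors. There is a trial of cost $\bigO{a}$ that succeeds with probability $\nrm{y}^2/\nrm{w}_1^2$, and on success returns a sample from $q^{(y)}$.
\end{lemma}

\begin{proof}
Pick $s$ with probability $|w_s|/\nrm{w}_1$ and then $j$ with probability $|R_{sj}|^2$. Accept with probability $|y_j|^2/(\nrm{w}_1\sum_s|w_s||R_{sj}|^2)$, which is at most $1$ by Cauchy--Schwarz. The index $j$ is returned with probability $|y_j|^2/\nrm{w}_1^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cplx}(b)]
Find $T$ and $S$ with failure probability $\eta/2$. Apply Lemma~\ref{lem:short} independently $\bigO{\log(1/\eta)}$ times, with $\delta$ a small constant times $\eps^2$. Attempts that exceed the time bound are aborted and assigned $\nrm{w}_1=\infty$. Call a candidate good if $\nrm{\tilde x-x}\leq\eps\nrm{x}/9$ and $\nrm{w}_1\leq c_0\kappa_F\nrm{x}$. For a large constant $c_0$ each candidate is good with probability at least $9/10$, so at least $4/5$ of them are good with probability $1-\eta/2$.

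Keep the half of the candidates with smallest $\nrm{w}_1$. All of them obey the bound on $\nrm{w}_1$, and at least $3/5$ of them are good. Compute their images under $S$ in time $\bigOt{k^2}$, and output the candidate whose image has the smallest median distance to all these images. This median is at most $4\eps\nrm{x}/9$. So the output is within $8\eps\nrm{x}/9$ of a good candidate, and within $\eps\nrm{x}$ of $x$. Lemma~\ref{lem:reject} gives the sampling cost.
\end{proof}

For a single sample, accuracy $\sqrt\eps$ is enough, because the first-order error of an unbiased estimator averages out. The same cancellation is used in randomised gate synthesis~\cite{Cam17}.

\begin{lemma}[Total variation error of an unbiased estimator]\label{lem:tv}
If $\E[\tilde x]=x$ and $\E\nrm{\tilde x-x}^2\leq\delta\nrm{x}^2$, then $\E[q^{(\tilde x)}]$ is $\bigO{\delta}$-close to $q^{(x)}$ in total variation distance, however $q^{(0)}$ is defined.
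\end{lemma}

\begin{proof}
Assume $\nrm{x}=1$, fix a set of indices, and let $\phi(v)$ be its probability under $q^{(v)}$. For $v\neq0$ we have $\phi(v)=\nrm{\Pi v}^2/\nrm{v}^2$ for a projector $\Pi$. So the first two real derivatives of $\phi$ are bounded by absolute constants on the ball $\nrm{v-x}\leq1/2$, and there
\[
|\phi(v)-\phi(x)-\phi'(x)(v-x)|=\bigO{\nrm{v-x}^2}.
\]
Outside the ball the same bound holds because $0\leq\phi\leq1$. Put $v=\tilde x$ and take expectations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cplx}(c)]
Let $\delta$ be a small constant times $\eps$. Apply Lemma~\ref{lem:skeleton} with $\eta=\delta$, then Lemma~\ref{lem:short} once, and then repeat the trial of Lemma~\ref{lem:reject} until it succeeds. If the first step succeeds, then by Lemma~\ref{lem:tv} the output is $\bigO{\delta}$-close to $q^{(x)}$. By Markov's inequality, $\nrm{\tilde x}\geq\nrm{x}/2$ and $\nrm{w}_1^2\leq\kappa_F^2\nrm{x}^2/\delta$ except with probability $\bigO{\delta}$. In that case $\bigOt{\kappa_F^2/\delta}$ trials suffice with probability $1-\delta$. So stopping the whole procedure at the claimed time bound changes its distribution by only $\bigO{\delta}$.
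\end{proof}

\section{Optimality of Algorithm~\ref{alg:main}}

As in~\cite{CHKO26}, our instances contain a block of unknown signs followed by a Hadamard transform. All magnitudes are fixed, so samples and norms reveal nothing, and each access reveals at most one sign. We take the block to be very long and plant a small bias in it. This produces the dependence on $\eps$ and $\rho$.

\subsection{The hard instances}

Let $K$ be the largest power of two with $1+12K/\kappa^2\leq F^2$, so that $K=\Theta(\kappa^2F^2)$. Let $H$ be the symmetric orthogonal $K\times K$ Hadamard matrix. Given $0<\gamma\leq1/100$ and a hidden string $s\in\{0,1\}^K$, set
\[
\alpha:=2\gamma/\rho,\qquad \theta:=\alpha Hs/\sqrt K,\qquad\text{so that}\quad\nrm{\theta}\leq\alpha\leq1/50 .
\]
Let $G$ be an $m'\times K$ matrix with independent entries $\pm1/\sqrt{m'}$, whose signs in column $l$ have mean $\theta_l$. Let $g\in\R^{m'}$ have all entries $1/\sqrt{m'}$. The general instance is
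\begin{equation}\label{eq:inst1}
A=(1)\oplus\frac2\kappa\begin{pmatrix}G&0\\H&-I\end{pmatrix},\qquad b=\Big(1,\frac\rho\kappa g,0\Big).
\end{equation}
For $\rho=1$ we also use the consistent instance
\begin{equation}\label{eq:inst2}
A=(1)\oplus\frac2\kappa\begin{pmatrix}g^T&0\\G^T&-H\end{pmatrix},\qquad b=\Big(0,\frac2\kappa,0\Big).
\end{equation}
Both have $\nrm{A}_F\leq F$. Let $x^{\mathrm{last}}$ denote the last $K$ coordinates of $x=A^+b$.

\begin{lemma}[The solution encodes the string]\label{lem:hard}
Let $\delta>0$ and let $m'$ be large enough. For every $s$, with probability at least $1-\delta$ these instances satisfy~\eqref{eq:promise}, $1\leq\nrm{x}^2\leq2$, and $\nrm{x^{\mathrm{last}}-\gamma s/\sqrt K}\leq\gamma/30$.
\end{lemma}

\begin{proof}
We have $\E[G^Tg]=\theta$ and $\E[G^TG]=I+\theta\theta^T-\mathrm{diag}(\theta_l^2)$, which is within $\alpha^2$ of $I$. By the law of large numbers, with probability at least $1-\delta$,
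\[
\nrm{G^Tg-\theta}\leq\alpha/100,\qquad \nrm{G^TG-I}\leq1/100 .
\]
Then the column Gram matrix of the block matrix in~\eqref{eq:inst1} is within $0.01$ of a matrix with eigenvalues $(3\pm\sqrt5)/2$. The row Gram matrix of the block matrix in~\eqref{eq:inst2} is within $0.04$ of $(1)\oplus2I$. So both block matrices have full rank and singular values in $[1/2,2]$. As $\kappa\geq4$, this gives $\nrm{A}=1$ and $\nrm{A^+}\leq\kappa$.

For~\eqref{eq:inst1} the solution is $x=(1,\frac\rho2G^+g,\frac\rho2HG^+g)$, and the residual has norm at most $\rho/\kappa$. The claims follow from $H\theta=\alpha s/\sqrt K$ and
\[
\nrm{G^+g-\theta}=\nrm{(G^TG)^{-1}G^Tg-\theta}\leq1.01\alpha/99+\alpha/100\leq\alpha/30 .
\]
For~\eqref{eq:inst2} the solution is $x=(0,z,HG^Tz)$, where $z$ minimises $z^T(I+GG^T)z$ subject to $g^Tz=1$. Thus $z=\lambda(I+GG^T)^{-1}g$ and $\nrm{x}^2=\lambda$, where
\[
\lambda^{-1}=1-g^TG(I+G^TG)^{-1}G^Tg\in[1-\alpha^2,1].
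\]
The matrix $2\lambda(I+G^TG)^{-1}$ is within $1/99$ of $I$. Hence $2G^Tz=2\lambda(I+G^TG)^{-1}G^Tg$ is within $\alpha/30$ of $\theta$, as before.
\end{proof}

Note that for $\rho\leq\kappa$ the instance~\eqref{eq:inst1} has $\nrm{Ax}\geq1\geq\nrm{b}/\sqrt2$.

\subsection{Learning one bit of the string}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose the algorithm makes at most $\mathcal T$ accesses on valid inputs, and cut it off after $\mathcal T$ accesses on all others. Fix $j\in[K]$ and all bits of $s$ except $s_j$. Let $\mathbb P_0$ and $\mathbb P_1$ be the laws of the transcript, including the random coins, for $s_j=0$ and $s_j=1$.

Flipping $s_j$ changes every $\theta_l$ by $\alpha/K$. Put $\zeta:=2\alpha/K=4\gamma/(\rho K)$. The log-likelihood ratio $\ln(d\mathbb P_1/d\mathbb P_0)$ is a sum of at most $\mathcal T$ increments, one for each new sign that is read. Each increment has absolute value at most $(\alpha/K)/(1-\alpha)\leq\zeta$. Its conditional mean under $\mathbb P_1$ is a relative entropy, which is at most the $\chi^2$-divergence, hence at most $(\alpha/K)^2/(1-\alpha^2)\leq\zeta^2$. By Pinsker's inequality,
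\begin{equation}\label{eq:pinsker}
\nrm{\mathbb P_1-\mathbb P_0}_{TV}\leq\sqrt{\mathcal T\zeta^2/2}.
\end{equation}
If $\mathcal T\zeta^2\leq1/2$, the Azuma--Hoeffding inequality bounds the probability that the log-likelihood ratio exceeds $1$, and so every event $E$ satisfies
\begin{equation}\label{eq:azuma}
\mathbb P_1[E]\leq e\,\mathbb P_0[E]+\exp\big(-1/(8\mathcal T\zeta^2)\big).
\end{equation}
From now on $s$ is uniformly random.

(a) Take $\gamma=100\eps$ and $\delta=1/100$. If the conclusion of Lemma~\ref{lem:hard} holds and the algorithm succeeds, then $\nrm{\tilde x^{\mathrm{last}}-\gamma s/\sqrt K}\leq\gamma/30+\sqrt2\eps\leq\gamma/20$. Rounding each entry to the nearer of $0$ and $\gamma/\sqrt K$ then recovers all but $K/100$ bits of $s$. So for some $j$, the preprocessing and one query predict $s_j$ with probability at least $0.99^2\cdot2/3>0.65$. By~\eqref{eq:pinsker} this forces $\mathcal T\zeta^2\geq0.18$, that is, $\mathcal T=\Omega(K^2\rho^2/\eps^2)$.

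(b) Take $\gamma=10\sqrt\eps$ and $\delta=\eps$. For $a\in\{0,1\}$ let $\mu_a$ be the overall probability that the output is a coordinate $j$ of the last block with $s_j=a$. Under the conclusion of Lemma~\ref{lem:hard}, $q^{(x)}$ gives the coordinates with $s_j=0$ mass at most $\gamma^2/900\leq\eps$. It gives those with $s_j=1$ mass at least $\frac{\gamma^2}2(\nrm{s}_1/K-1/15)$, which exceeds $21\eps$ on average over $s$. Allowing for the errors $\eps$ and $\delta$, we get $\mu_0\leq3\eps$ and $\mu_1\geq19\eps$.

We may assume $\mathcal T\zeta^2\leq1/2$, since otherwise we are done. Apply~\eqref{eq:azuma} to the event that the output is $j$, average over the other bits, and sum over $j$. This gives
\[
19\eps\leq3e\eps+K\exp\big(-1/(8\mathcal T\zeta^2)\big).
\]
Therefore $\mathcal T\geq1/(8\zeta^2\ln(K/\eps))=\Omega\big(K^2\rho^2/(\eps\log(K/\eps))\big)$.
\end{proof}

\section{Applying other functions to the singular values}

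In this section $F:=\nrm{A}_F\geq1$, and we run Steps 2--5 of Algorithm~\ref{alg:main} on $(A/F,b)$. The matrices $J$ and $M$ of~\eqref{eq:mean} are built from $A/F$, so the first block of $e^{lFJ}(0,b)$ is $\sin(lA^\dagger)b$.

\begin{lemma}[Sine polynomials]\label{lem:sine}
Given the coefficients of $g(\sigma)=\sum_{l=1}^dc_l\sin(l\sigma)$, we can compute in expected time $\bigO{d^4F^4}$ a sparse combination $X$ of rows of $A$ with
\[
\E[X]=g(A^\dagger)b,\qquad \E\nrm{X}^2=\bigO{\log^2(2d)\,\nrm{g}_\infty^2\nrm{b}^2}.
\]
\end{lemma}

\begin{proof}
The output is linear in $b$, so assume $\nrm{b}=1$. Set $h=1/(dF)$, draw independent $N_1,\dots,N_d\sim\mathrm{Poisson}(F/h)$, and let $N$ be their sum. Let $\beta_t$ be the sum of those $c_l$ for which $N_1+\dots+N_l=N-t$. The expected cost is $\bigO{\E[r^2]}=\bigO{d^4F^4}$. With $c_0:=0$ define
\[
\omega_d:=c_d(0,b),\qquad \omega_{l-1}:=M^{N_l}\omega_l+c_{l-1}(0,b).
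\]
Then $\psi_N=\omega_0$, and $\psi_t=M^a\omega_l$ for $t=N-(N_1+\dots+N_l)+a$ with $0\leq a<N_l$. The vector $\omega_l$ depends only on $N_{l+1},\dots,N_d$. Since $\E[M^{N_l}]=e^{FJ}$, we have
\[
\E[\omega_l]=\sum_{l'\geq l}c_{l'}e^{(l'-l)FJ}(0,b).
\]
For $l=0$, together with Lemma~\ref{lem:energy}, this gives the claimed mean.

The function $\sum_{l'\geq l}c_{l'}e^{il'\sigma}$ is $2i$ times the convolution of $g$ with a modulated Dirichlet kernel, so it is bounded by some $\Lambda=\bigO{\log(2d)\nrm{g}_\infty}$. As $e^{FJ}$ is unitary, $\nrm{\E[\omega_l]}\leq\Lambda$. Write $\Var\omega:=\E\nrm{\omega}^2-\nrm{\E[\omega]}^2$. From $\E(1+h^2)^{N_l}=e^{1/d}$ we get
\[
\Var\omega_{l-1}=\E\nrm{M^{N_l}\omega_l}^2-\nrm{\E[\omega_l]}^2\leq e^{1/d}\Var\omega_l+(e^{1/d}-1)\Lambda^2 .
\]
Since $\Var\omega_d=0$, it follows that $\E\nrm{\omega_l}^2\leq e\Lambda^2$ for all $l$. Finally, group the terms in Lemma~\ref{lem:energy} by $l$ and use independence:
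\[
\E\nrm{X}^2\leq\E\nrm{\omega_0}^2+3\sum_{l=1}^d\E\big[h^2N_l(1+4h^2)^{N_1+\dots+N_l}\big]\,\E\nrm{\omega_l}^2 .
\]
The first expectation in each summand equals $hF(1+4h^2)e^{4lhF}=\bigO{1/d}$, so the total is $\bigO{\Lambda^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:svt}]
Taylor's formula on $[1-1/L,1]$ gives $|f'(1)|\leq3L$. Continue $f$ on $[1,1+1/L]$ by the cubic that matches $f(1)$ and $f'(1)$ and has a double zero at the right endpoint. Continue by zero up to $\pi$, and then as an odd $2\pi$-periodic function. The extension is bounded by $\bigO{1}$, and its derivative is $\bigO{L^2}$-Lipschitz.

Let $f_d$ be its trigonometric interpolant of degree $d$ at the multiples of $2\pi/(2d+1)$. This is a sine polynomial whose coefficients can be computed in time $\bigO{d^2}$. By Jackson's theorem the best approximation of degree $d$ has error $\bigO{L^2/d^2}$, and interpolation has Lebesgue constant $\bigO{\log(2d)}$~\cite{Zyg02}. So $\nrm{f-f_d}_\infty=\bigO{L^2d^{-2}\log(2d)}$.

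Put $d_\nu=2^\nu\lceil L\rceil$ for $\nu=0,1,\dots$, stopping at the first $\nu$ for which this bound is at most $\eps/2$. Then $4^\nu=\bigOt{1/\eps}$ throughout. The last interpolant is the sum of $g_0:=f_{d_0}$ and the differences $g_\nu:=f_{d_\nu}-f_{d_{\nu-1}}$, and $\nrm{g_\nu}_\infty$ is at most $4^{-\nu}$ times a logarithmic factor. Estimate each $g_\nu(A^\dagger)b$ by averaging $\bigOt{1+16^{-\nu}/\eps^2}$ runs of Lemma~\ref{lem:sine}, so that the variances add up to at most $\eps^2\nrm{b}^2/100$. The expected time is
\[
\sum_\nu\bigOt{L^4F^4(16^\nu+\eps^{-2})}=\bigOt{L^4F^4/\eps^2},
\]
where all hidden factors are poly-logarithmic in $L/\eps$. Markov's inequality for the squared error and for the time completes the proof.
\end{proof}

This bound is optimal up to logarithmic factors. Indeed, there is an admissible $f$ with $L=\bigO{\kappa}$ that equals $1/(2\kappa\sigma)$ on $[1/\kappa,1]$. On the instance~\eqref{eq:inst2} we have $\nrm{b}=2/\kappa$, so approximating $f(A^\dagger)b$ to within $\eps\nrm{b}$ gives $x$ to relative error $4\eps$, and the proof of Theorem~\ref{thm:lower}(a) applies.

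\section{Discussion}

We have determined the cost of regression under length-square access as a function of $\kappa$, $\nrm{A}_F$, $\rho$ and $\eps$. The answer is tight up to a constant factor for queries to the solution, and up to logarithmic factors for sampling. For consistent systems the classical cost is the fourth power of the quantum cost $\kappa_F$ at every condition number.

Some questions remain. Our hard instances have rank $\Theta(\kappa_F^2)$. If the rank $k\geq3$ is promised to be much smaller, the same construction with a smaller $K$ gives only $\Omega(k^2\rho^2/\eps^2)$, which leaves a gap to Theorem~\ref{thm:cplx}(b). The sampling lower bound counts accesses in the worst execution, and we have not determined the best expected cost. Finally, like earlier work we assume exact arithmetic, and it would be useful to know how many bits of precision Algorithm~\ref{alg:main} needs.

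\end{document}
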